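# Tight Bounds for Online Non-Uniform Buy-at-Bulk Network Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the competitive ratio of online non-uniform multicommodity buy-at-bulk in undirected edge-weighted graphs, with $k$ unit demands, is $\Theta(\log^2k/\log\log k)$. The upper bound is achieved by a deterministic polynomial-time algorithm. The lower bound holds for randomized algorithms, even with a single sink. For node-weighted graphs on $n$ vertices we give a polynomial-time $O(\log n\log k)$-competitive algorithm when $k$ is polynomial in $n$. We also treat arbitrary demands and penalties.

## 1. Introduction

### The problem

An undirected graph on $n$ vertices is known in advance. Each *element* $e$, meaning a vertex or an edge, has a fixed cost $c_e\ge0$ and a length $\ell_e\ge0$. The instance is *edge-weighted* if both vanish on vertices. The general case is called *node-weighted*.

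Requests $i=1,\dots,k$ arrive online. Request $i$ has endpoints $s_i\ne t_i$ in the same component, a demand $d_i\ge1$, and a penalty $q_i\in[0,\infty]$. The algorithm must irrevocably choose an $s_i$–$t_i$ path $P_i$ or reject the request. It pays

$$c\Big(\bigcup_iP_i\Big)+\sum_{i\text{ routed}}d_i\,\ell(P_i)+\sum_{i\text{ rejected}}q_i .$$

When all penalties are infinite, this is the standard two-metric form of non-uniform buy-at-bulk. It is equivalent, up to a constant factor, to the form with subadditive cost functions [CHKS, CEKP].

Write $W=\sum_id_i$ and $D=\max_id_i$, and let $\mathrm{OPT}$ be the offline optimum. Logarithms are binary. Randomized algorithms face an oblivious adversary.

### Previous results

Chakrabarty, Ene, Krishnaswamy and Panigrahi [CEKP] obtained the ratio $O(\alpha\beta\gamma\log^5n)$ for unit demands. Here $\alpha$ is the junction-tree approximation factor, $\beta$ is the single-sink integrality gap, and $\gamma$ is the single-sink competitive ratio. Nagarajan and Shen [NS] improved this to $O(\alpha\beta\gamma\log^3n)$. To our knowledge, the best previous bounds are the following.

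* **Edge weights.** With $\alpha,\beta=O(\log k)$ and Meyerson's $\gamma=O(\log^4n)$ [M], as used in [CEKP], the ratio is $O(\log^2k\log^7n)$. The lower bound is $\Omega(\log k)$ [IW].
* **Node weights.** The ratio is $O(k^\varepsilon\,\mathrm{polylog}\,n)$ in polynomial time and polylogarithmic in quasi-polynomial time [CEKP].
* **General demands.** These lose a further factor $O(\log D)$.

The authors of [CEKP] asked for a polynomial-time polylogarithmic ratio with node weights. They also asked whether the dependence on $D$ can be removed.

Better online bounds are known in special cases. The ratio is $O(\log k)$ for uniform single-sink buy-at-bulk [GRTU]. It is $O(\log n\log k)$ for node-weighted Steiner forest, the case $\ell\equiv0$ [BEV]. Offline, Gholami and Hajiaghayi [GH] recently obtained an $O(\log^2k/(\log\log k)^2)$-approximation.

### New results

All our algorithms allow penalties, and none needs to know $k$ or $W$.

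**Theorem 1.** For edge-weighted graphs there is a deterministic polynomial-time online algorithm with competitive ratio
$$O\!\left(\frac{\log k\,\log W}{\log\log W}\right).$$

**Theorem 2.** Let $k$ be sufficiently large and $k\le W\le2^{k^{1/4}}$. Every randomized online algorithm has ratio $\Omega(\log k\log W/\log\log W)$ on edge-weighted single-sink instances with at most $k$ requests, total demand at most $W$, and infinite penalties. For $W=k$, unit demands suffice.

Thus the optimal ratio for unit demands is $\Theta(\log^2k/\log\log k)$.

**Theorem 3.** For node-weighted graphs there is a randomized polynomial-time online algorithm with ratio
$$O\!\left(\log n\log W+\frac{\log k\,\log W}{\log\log W}\right).$$
For unit demands and $k\le n^{O(1)}$, as holds when the pairs are distinct, this is $O(\log n\log k)$.

Theorem 3 answers the first question of [CEKP]. Its unit-demand bound cannot be improved to $o(\log^2n)$ in polynomial time unless $\mathrm{NP}\subseteq\mathrm{BPP}$, by Korman's lower bound for online set cover [K].

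**Theorem 4.** For edge-weighted graphs and arbitrary demands there is a randomized polynomial-time online algorithm with ratio $O(\log^6(nk))$.

Theorems 2 and 4 answer the second question for edge weights. The dependence on $D$ can be removed from a bound polylogarithmic in $n$ and $k$. Unlike offline, it cannot be removed from a bound polylogarithmic in $k$ alone.

For distinct unit-demand pairs, the ratios in Theorems 1 and 3 are smaller than even the $\log^3n$ overhead of the earlier reduction. We do not improve the directed results of [CEKP]. Our lower-bound graphs have size superpolynomial in $k$, so Theorem 2 gives tightness in terms of $k$ and $W$, not $n$.

### Ideas and credit

A request tries geometrically increasing length bounds. At each bound it spends a small budget on placing *hubs* near its endpoints, one for each cost scale. Once all these hubs exist, they form a chain of $O(\log k)$ links. We cannot afford to buy every link, so we route through a sparse spanner on the hubs.

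An ordinary greedy spanner would stretch the chain to $O(\log^2k)$ links. Our online spanner needs only $O(\log^{3/2}k)$. This slack lets us space the length bounds by a factor $\log^{1/4}W$, which yields the optimal denominator.

We build on the following ideas.

* Separated centers and high-girth graphs come from online Steiner forest [AAB, BC]. Mixed cost–length metrics appear in, for example, [HHZ]. These tools are combined offline in [GH], where an LP supplies the length bounds and requests are sorted by them.
* Our deposits resemble rent-or-buy witnesses [AAB, U]. The multiplicative updates and their rounding follow online set cover [AAABN].
* Spanners with better stretch for distant pairs are known offline; see [BP]. Lemma 5 is an online, node-weighted analogue.
* The lower bound uses a product of the diamond graphs of [IW]. It is inspired by the lower bound for online priority Steiner tree [A] and the simulation of priorities by demands [CGNS].
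* Section 6 uses random shifts [MPX, EN] and a counting argument similar to that of [FG].

The proofs are self-contained apart from the Chernoff bound.

## 2. An online spanner lemma

Consider the following game. Nodes $z$ have weights $\mu(z)>0$, revealed when they first appear. *Chains* $z_0,\dots,z_p$ arrive online. Consecutive nodes of a chain are distinct, and their weights differ by a factor of at most 2.

A consecutive pair is a *link*. Its *price* is the smaller of its two weights. While processing a chain, we may buy any of its links.

**Lemma 5.** Let $r\ge1$ be an integer. Suppose at most $4^{r^2}$ nodes appear, with total weight $\Phi$. A deterministic polynomial-time algorithm pays at most $129\Phi$ in total and, after each chain, joins $z_0$ to $z_p$ by a walk of at most $16r^2\lceil p/r\rceil$ bought links.

**Proof.** We maintain two graphs.

* $F$ consists of bought links and has no cycle of length at most $2r$. It carries an orientation with out-degrees at most 128. Distances and cycles in $F$ ignore the orientation.
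* $F'$ is a graph on certain nodes called *landmarks*. Each of its edges represents a walk of at most $5r$ bought links.

*Step 1.* Process each link $uv$ of the chain. If $\mathrm{dist}_F(u,v)\le2r$, do nothing.

Otherwise, look for a directed path, possibly trivial, from $u$ or $v$ to a node of out-degree less than 128. If there is one, say from $u$, reverse it, buy $uv$, and add $u\to v$ to $F$. Both invariants of $F$ are preserved.

If there is no such path, call the link *blocked*. For each of its endpoints $z$ in turn, choose a landmark $L(z)$ within $F$-distance $2r$ of $z$. If none exists, make $z$ a landmark and set $L(z)=z$.

*Step 2.* Split the chain into $\lceil p/r\rceil$ blocks of at most $r$ links. In each block containing a blocked link, let $u$ be the start of the first blocked link and $v$ the end of the last.

If $\mathrm{dist}_{F'}(L(u),L(v))>2r$, buy the part of the chain from $u$ to $v$ and add $L(u)L(v)$ to $F'$. This edge represents at most $2r+r+2r$ bought links.

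*Length of the walk.* The ends of an unblocked link are within distance $2r$ in $F$. In a block with blocked links, $u$ and $v$ are joined through their landmarks by at most $4r+2r\cdot5r$ bought links. Each block therefore needs at most $2r^2+4r+10r^2\le16r^2$ links.

*Price of Step 1.* Charge each edge of $F$ to its tail in the final orientation. The total is at most $128\Phi$.

*Weight of the landmarks.* When $z$ becomes a landmark, every node reachable from it has out-degree 128. So $128^r$ directed walks of length $r$ start at $z$. They do not backtrack, and $F$ has no cycle of length at most $2r$, so their endpoints are distinct. Let $S(z)$ be the set of these endpoints. Each has weight at least $2^{-r}\mu(z)$, so $S(z)$ has weight at least $64^r\mu(z)$.

The sets $S(z)$ are disjoint. Indeed, $F$ never loses an edge, and a new landmark is at distance more than $2r$ from all earlier ones. The landmarks thus have total weight at most $64^{-r}\Phi$.

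*Price of Step 2.* The graph $F'$ has no cycle of length at most $2r+1$. A subgraph of minimum degree at least $4^r+1$ would have more than $4^{r^2}$ nodes, by counting non-backtracking walks of length $r$. Hence, by repeatedly removing a node of minimum degree, we can assign each edge of $F'$ to an endpoint so that each landmark receives at most $4^r$ edges.

An edge of $F'$ causes at most $r$ purchases. Every node involved is within $3r$ links of each of the edge's two landmarks. So the purchases cost at most $r8^r$ times the weight of either landmark. The total is at most
$$4^r\cdot r8^r\cdot64^{-r}\Phi=r2^{-r}\Phi\le\Phi.\qquad\blacksquare$$

## 3. Choosing a length bound online

### Conventions

Attach to every vertex a new leaf, with zero cost and length on the leaf and its edge, and move the requests to these leaves. Then replace each vertex length $\ell_v$ by an extra length $\ell_v/2$ on every incident edge. This doubles $n$ and preserves the problem. Now only edges have lengths, and terminals have zero cost.

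We may buy elements that we do not use. We may also route along walks, since shortcutting a walk to a path only lowers the cost.

For $h,\mu>0$, define
$$\delta_{h,\mu}(u,v)=\min_{P:\,u\text{–}v\text{ path}}\left(\frac{c(P)}\mu+\frac{\ell(P)}h\right).$$
This function satisfies the triangle inequality and is non-increasing in $h$ and $\mu$. It is computed by a shortest-path algorithm.

For now, assume that we know an integer $a\ge16$ with $k\le K:=2^a$. Let $\rho\ge2$ and $\sigma\ge2$ be integer parameters.

The cost of serving request $i$ alone is
$$\lambda_i=\min\Big\{q_i,\ \min_{P:\,s_i\text{–}t_i\text{ path}}\big(c(P)+d_i\ell(P)\big)\Big\}\le\mathrm{OPT}.$$
Requests with $\lambda_i=0$ are served for free and ignored below. Every other request has two sets of scales, in which negative exponents are allowed.

* Its *cost scales* are the powers of two in $[\lambda_i/K,\,2K\lambda_i]$. There are at most $2a+2$. The smallest, $\mu_i^0$, is less than $2\lambda_i/K$. The largest exceeds $K\lambda_i$.
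* Its *length scales* are the powers $h$ of $\rho$ with $\lambda_i/(\rho K)<\sigma d_ih\le\lambda_i$. There are at most $a+1$. The smallest satisfies $\sigma d_ih\le\lambda_i/K$. The largest satisfies $\rho\sigma d_ih>\lambda_i$.

### The framework

Request $i$ makes one *attempt* per length scale $h$, in increasing order, until one succeeds. The attempt has a virtual budget of $\rho\sigma d_ih$ and runs as follows.

1. Let $\nu$ be the least cost scale of $i$ with $\delta_{h,\nu}(s_i,t_i)\le2$. If there is none, forfeit the budget and fail.
2. The attempt's *tasks* are the triples $(u,h,\mu)$ where $u\in\{s_i,t_i\}$ and $\mu<\nu$ is a cost scale of $i$. While budget remains and some task $(u,h,\mu)$ is not *ready*, pay it the smaller of $\mu$ and the remaining budget.
3. If all tasks are ready, succeed and route the request along a walk of length at most $\sigma h$. Otherwise fail.

If every attempt fails, serve the request alone at cost at most $\lambda_i$.

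Sections 4 and 6 each define readiness, the effect of a payment, and the routing step. If an attempt finds $\nu=\mu_i^0$, it has no tasks. In that case we buy and use the path from Step 1, which has cost at most $2\mu_i^0$ and length at most $2h$. These paths cost $O(\mathrm{OPT})$ in total.

Let $Y$ be the sum of all payments and forfeits. Fix an optimal solution, with paths $P_i^*$. Call the attempt of $i$ at scale $h$ *good* if

* $\lambda_i\ge\mathrm{OPT}/K$,
* the optimum routes $i$, and
* $\ell(P_i^*)\le h$.

Its tasks are then also called good. Let $Y_{\rm good}$ be the total paid to good tasks.

**Lemma 6.**

(a) The length costs of successful attempts and the costs of requests served alone total at most $Y+\mathrm{OPT}$.

(b) $Y\le Y_{\rm good}+6\rho\sigma\,\mathrm{OPT}$.

(c) A good task $(u,h,\mu)$ of request $i$ has $c(P_i^*)>\mu$. At most $2a$ values of $\mu$ occur in good tasks.

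(d) The sum of $\mu$ over all tasks of all attempts is at most $K^3\,\mathrm{OPT}$.

**Proof.** (a) A failed attempt spends its whole budget. Success at scale $h$ has length cost at most $\sigma d_ih$. This equals the preceding attempt's budget, or is at most $\lambda_i/K$ if there was no preceding attempt. If all attempts fail, the last budget exceeds $\lambda_i$. Finally, $\sum_i\lambda_i/K\le\mathrm{OPT}$.

(b) In a good attempt, $c(P_i^*)\le\mathrm{OPT}\le K\lambda_i$. So the largest cost scale passes the test in Step 1, and nothing is forfeited.

The budgets of request $i$ form a geometric series of sum at most $2\rho\lambda_i$. Requests with $\lambda_i<\mathrm{OPT}/K$ therefore spend at most $2\rho\,\mathrm{OPT}$ in total. The same holds for requests rejected by the optimum, since $\lambda_i\le q_i$. Attempts with $h<\ell(P_i^*)$ spend at most $\sum_i2\rho\sigma d_i\ell(P_i^*)\le2\rho\sigma\,\mathrm{OPT}$.

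(c) Since $\mu<\nu$, we have $2<\delta_{h,\mu}(s_i,t_i)\le c(P_i^*)/\mu+1$. Thus $c(P_i^*)>\mu$, and $\mathrm{OPT}/K^2\le\mu<\mathrm{OPT}$.

(d) For one endpoint in one attempt, the sum is less than $\nu\le2K\,\mathrm{OPT}$. The total is at most $4(a+1)K^2\,\mathrm{OPT}\le K^3\,\mathrm{OPT}$. $\blacksquare$

## 4. Proof of Theorems 1 and 3

Assume for now that we also know an integer $b\ge a$ with $W\le2^b$. Set
$$r=\lceil\sqrt a\,\rceil,\qquad\sigma=36+38\cdot16r^2\left\lceil\frac{4a+1}r\right\rceil=O(a^{3/2}),\qquad\rho=\lceil b^{1/4}\rceil,$$
$$B=1+\left\lceil\frac{5b}{\log\rho}\right\rceil=O\!\left(\frac b{\log b}\right),\qquad R=24a+B.$$

The *class* of a task $(u,h,\mu)$ is the pair $(h,\mu)$.

**Fact 7.** For each $\mu$, at most $B$ classes $(h,\mu)$ occur.

**Proof.** If $\mu$ is a cost scale of $i$, then $\mu/(2K)\le\lambda_i\le K\mu$. As $1\le d_i\le2^b$, every length scale of $i$ satisfies
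$$\frac{\mu}{2\rho K^22^b}<\sigma h\le K\mu.$$
The ends of this interval have ratio at most $\rho2^{5b}$. $\blacksquare$

### 4.1 Readiness and payments

Each class keeps its own set of *centers* and its own *deposits*, all located at terminals. Each vertex $v$ has one variable $x_v$, initially zero and shared by all classes. Define
$$N(u,h,\mu)=\Big\{v:\ c_v>\mu\text{ and some }u\text{–}v\text{ path }P\text{ has }\frac{c(P)-c_v}\mu+\frac{\ell(P)}h\le2\Big\}.$$
In edge-weighted graphs these sets are empty.

A task $(u,h,\mu)$ is **ready** if at least one of the following holds:

* its class has a center $z$ with $\delta_{h,\mu}(u,z)\le18$;
* $\sum_{v\in N(u,h,\mu)}x_v\ge1$.

A **payment** $y\le\mu$ to a task that is not ready has two effects.

* It is deposited at $u$ in class $(h,\mu)$. If the class's deposits within $\delta_{h,\mu}$-distance 9 of $u$ now total at least $\mu$, then $u$ becomes a center of the class, with *weight* $\mu$.
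* For each $v\in N(u,h,\mu)$, the variable $x_v$ increases by $(x_v+1/n)\,y/(Rc_v)$.

A payment of $\mu$ makes the task ready, so an attempt pays each task at most once. All payments, and the success or failure of every attempt, are deterministic.

**Lemma 8.**

(a) The centers of all classes have total weight at most $Y$.

(b) $\sum_vc_vx_v\le2Y/R$.

(c) For each $v$, the payments to tasks with $v\in N(u,h,\mu)$ total at most $2Rc_v\ln(4n)$.

**Proof.** (a) Centers of one class are more than 18 apart. Their balls of radius 9 are disjoint, and each contains deposits of at least $\mu$.

(b) Let $N=N(u,h,\mu)$ for a task receiving a payment $y$. The task is not ready, so $\sum_{v\in N}(x_v+1/n)\le2$. Thus $\sum_vc_vx_v$ increases by at most $2y/R$.

(c) Each such payment multiplies $x_v+1/n$ by $1+y/(Rc_v)$. This factor lies between $\exp(y/(2Rc_v))$ and 2. The quantity starts at $1/n$ and is less than 2 before each update, so it never exceeds 4. $\blacksquare$

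**Lemma 9.** $Y_{\rm good}\le(12aB+2R\ln(4n))\,\mathrm{OPT}$. In edge-weighted graphs, $Y_{\rm good}\le12aB\,\mathrm{OPT}$.

**Proof.** Fix a class $(h,\mu)$. For every terminal $u$ with a good task in this class, fix an optimal path starting at $u$, of length at most $h$ and cost more than $\mu$. Such a path exists by Lemma 6(c). List its vertices and edges in order from $u$. Let $g$ be the first element at which the cumulative cost exceeds $\mu$.

*Case 1: $g$ is a vertex with $c_g>\mu$.* Then $g\in N(u,h,\mu)$. Apply Lemma 8(c) to every vertex of the optimum. Over all classes together, tasks in this case receive at most $2R\ln(4n)\,\mathrm{OPT}$. This case does not arise in edge-weighted graphs.

*Case 2: $g$ is an edge with $c_g>\mu$.* Group these terminals by the vertex preceding $g$. There are at most $2\,\mathrm{OPT}/\mu$ groups. Each terminal is within $\delta_{h,\mu}$-distance 2 of that vertex, so each group has diameter at most 4.

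*Case 3: $c_g\le\mu$.* Let $Q_u$ be the set of elements up to and including $g$. It has cost in $(\mu,2\mu]$ and length at most $h$. Choose a maximal family of pairwise disjoint sets $Q_z$. It has at most $\mathrm{OPT}/\mu$ members.

Assign each $u$ to a chosen set $Q_z$ that meets $Q_u$. If $u$ and $u'$ are both assigned to $Q_z$, then $Q_u\cup Q_z\cup Q_{u'}$ is connected in the vertex–edge incidence graph. It therefore contains a $u$–$u'$ path, of cost at most $6\mu$ and length at most $3h$. So these groups have diameter at most 9.

Cases 2 and 3 give at most $3\,\mathrm{OPT}/\mu$ groups of diameter at most 9. When the deposits in a group first reach $\mu$, the depositing terminal becomes a center. From then on, every task of this class at a terminal of the group is ready. Each group thus receives at most $2\mu$, for a total of $6\,\mathrm{OPT}$ per class.

By Lemma 6(c) and Fact 7, good tasks occur in at most $2aB$ classes. $\blacksquare$

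### 4.2 Assigning hubs

Give every vertex $v$ a set of $R$ *tickets*, each with an independent uniform threshold in $(0,1)$. A ticket is *issued* once $x_v$ reaches its threshold. We buy $v$ when its first ticket is issued.

Let $Z$ be the sum of $c_v$ over all issued tickets. These purchases cost at most $Z$, and $\mathbb E Z\le2Y$ by Lemma 8(b).

In a successful attempt, assign each task $(u,h,\mu)$ a *hub* of its class, with weight $\mu$, by the first applicable rule.

1. If the class has a center within distance 18 of $u$, use that center.
2. Let $T$ be the set of issued tickets on $N(u,h,\mu)$. If an earlier *ticket hub* of the class has a stored set meeting $T$, use that hub.
3. Create a new ticket hub at $u$, with stored set $T$, and use it.

Ticket hubs are not centers and do not affect readiness. In edge-weighted graphs Rule 1 always applies, so no randomness is needed.

In each case there is an *access walk* from $u$ to its hub, of length at most $18h$, whose unbought elements cost at most $18\mu$. Under Rule 2, it consists of two paths from the definition of $N$. They meet at the vertex of a shared ticket, which is already bought.

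**Lemma 10.** The hubs have expected total weight at most $9Y+\mathrm{OPT}$.

**Proof.** Centers contribute at most $Y$.

Call a ticket hub *full* if it stores at least $R/2$ tickets. A full hub of weight $\mu$ charges $2\mu/R$ to each stored ticket. Stored sets in one class are disjoint, and a ticket on $v$ is stored only in classes with $\mu<c_v$. These powers of two sum to less than $2c_v$. By Fact 7, the ticket is charged at most $4Bc_v/R\le4c_v$. Full hubs therefore have expected weight at most $4\,\mathbb EZ\le8Y$.

Now consider a task of a successful attempt to which Rule 1 does not apply. Which tasks these are, and the value of $x$ when each is processed, do not depend on the thresholds. Since the task is ready, $|T|$ is a sum of independent indicators with mean
$$R\sum_{v\in N(u,h,\mu)}\min(1,x_v)\ge R.$$
The Chernoff bound gives $\Pr[|T|<R/2]\le e^{-R/8}\le K^{-3}$. By Lemma 6(d), ticket hubs that are not full have expected total weight at most $\mathrm{OPT}$. $\blacksquare$

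### 4.3 Routing

Run a separate copy of Lemma 5 for each length scale $h$. At most $2k(2a+2)\le4^a\le4^{r^2}$ hubs appear in one copy.

Consider a successful attempt with at least one task. Write $z(u,\mu)$ for the hub assigned to $(u,h,\mu)$. Submit the chain

$$z(s_i,\mu_i^0),\ z(s_i,2\mu_i^0),\ \dots,\ z(s_i,\nu/2),\ z(t_i,\nu/2),\ \dots,\ z(t_i,\mu_i^0),\tag{1}$$

merging the middle two hubs if they coincide. The chain has at most $4a+1$ links.

A link of price $\mu$ is realized in the graph by the access walks of its two hubs. For the middle link, we add the $s_i$–$t_i$ path from Step 1 of the attempt, which has cost at most $2\nu=4\mu$ and length at most $2h$. In both cases the resulting walk has length at most $38h$, and its unbought elements cost at most $54\mu$. Whenever Lemma 5 buys a link, we buy this walk.

We also buy the access walks at the two ends of the chain. They cost at most $36\mu_i^0\le72\lambda_i/K$. The request is routed along them and the walk supplied by Lemma 5. By the choice of $\sigma$, the route has length at most $\sigma h$.

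### 4.4 Total cost

The expected cost has four parts.

* Length costs and requests served alone contribute at most $Y+\mathrm{OPT}$.
* Ticket purchases contribute at most $2Y$.
* Links contribute at most $54\cdot129\,(9Y+\mathrm{OPT})$.
* End access walks and attempts without tasks contribute $O(\mathrm{OPT})$.

The total is $O(Y+\mathrm{OPT})$. Since $a\le b$, we have $\rho\sigma=O(ab^{3/4})=O(ab/\log b)$. Lemmas 6(b) and 9 now give the ratio

$$O\!\left(\frac{ab}{\log b}+R\log n\right),\tag{2}$$

where the second term is absent for edge weights.

The algorithm performs polynomially many shortest-path computations and updates, on rationals of polynomial size. The bits of the thresholds can be sampled as needed.

It remains to remove the knowledge of $a$ and $b$. Let them be the least powers of two, at least 16, that are valid for the requests seen so far, including the current one. Restart the algorithm whenever either changes. The requests in each epoch have optimum at most $\mathrm{OPT}$.

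At each restart, $ab/\log b$ grows by a factor of at least $8/5$. So the first terms of (2) sum to a constant times the last one.

For the second terms, let $a_j,b_j,B_j$ be the parameters of epoch $j$, and let $a,b$ be their final values. There are at most $2\log b$ epochs, so $\sum_jB_j=O(b)$. The values $a_j$ sum to at most $2a$ over the first epoch and the epochs started by a change of $a$. Over the other epochs they sum to at most $2b$, because $a_j\le b_j$ and those $b_j$ are distinct powers of two. Hence the values of $R$ sum to $O(b)$.

Since $a=O(\log k)$ and $b=\Theta(\log W)$, Theorems 1 and 3 follow. $\blacksquare$

## 5. Proof of Theorem 2

This section uses its own notation. Set
$$a=2\left\lfloor\frac{\log k}4\right\rfloor,\qquad M=2^a,\qquad B=\left\lfloor\frac{\log W}{4\log\log W}\right\rfloor,\qquad\rho=aB.$$
We have $M\le\sqrt k$, $B\le k^{1/4}/4$, and $2\le\rho\le\log^2W$. Therefore

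$$B\le2^{a/2},\qquad BM\le k,\qquad M\rho^B\le W.\tag{3}$$

We prove a lower bound of $aB/24$.

### The graph

*Positions* are the integers $0,\dots,M$. Positions $0$ and $M$ have depth 0. Any other position $x$ has depth $\mathrm{dep}(x)=i$ if it is an odd multiple of $m_i:=M/2^i$.

For $1\le i\le a$, divide $[0,M]$ into $2^{i-1}$ *level-$i$ intervals* of length $2m_i$. The midpoint of such an interval has depth $i$, and all its interior positions have depth at least $i$. For $y\in\{1,\dots,M\}$, let $I_i(y)$ be the level-$i$ interval containing $[y-1,y]$.

The graph has layers $p=1,\dots,B$.

* **Vertices.** At position $x$, layer $p$ has one vertex for each binary $p\times\mathrm{dep}(x)$ matrix, called its *label*.
* **Horizontal edges.** Layer $p$ has an edge $(y,\tau)$ for each $y\in\{1,\dots,M\}$ and each binary $p\times a$ matrix $\tau$. It joins the vertices at positions $y-1$ and $y$ labelled by the first $\mathrm{dep}(y-1)$ and the first $\mathrm{dep}(y)$ columns of $\tau$, respectively. It has cost 1 and length 0.
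* **Vertical edges.** Each vertex of layer $p+1$ is joined to the vertex of layer $p$, at the same position, obtained by deleting the last row of its label. This edge has cost 0 and length $\rho^{-p}$.

The sink is the unique vertex at position 0 in layer $B$.

### The requests

Choose an independent fair bit $\xi(p,I)$ for every layer $p$ and every interval $I$ of every level.

The *stages* are the pairs $(p,i)$ with $1\le p\le B$ and $a/2<i\le a$, in lexicographic order. In stage $(p,i)$, each level-$i$ interval $I$ issues one request of demand $m_i\rho^{p-1}$. Its source lies in layer $p$ at the midpoint of $I$. Entry $(q,j)$ of the source's label is $\xi(q,J)$, where $J$ is the level-$j$ interval containing $I$.

There are at most $BM$ requests, of total demand at most $M\rho^B$. By (3), these are within the required bounds.

### The optimum

For each $y$, buy the edge $(y,\tau)$ of layer $B$ with $\tau_{q,j}=\xi(q,I_j(y))$. For $0<y<M$ and $j\le\mathrm{dep}(y)$, we have $I_j(y)=I_j(y+1)$. So these edges form a path starting at the sink, of cost $M$ and length 0.

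A source in layer $p$ reaches this path by vertical edges of total length at most $2\rho^{-p}$. Each stage therefore has length cost at most $2^{i-1}\cdot2m_i/\rho=M/\rho$. There are $aB/2$ stages, so $\mathrm{OPT}\le2M$.

### The online cost

Fix a deterministic algorithm. It *buys* an edge when it first routes over that edge. Call a horizontal edge $(y,\tau)$ *$(p,i)$-correct* if its layer is at least $p$ and
$$\tau_{p,j}=\xi(p,I_j(y))\quad\text{for all }j\le i.$$

Consider the request of interval $I$ in stage $(p,i)$. Follow its route until it first enters layer $p-1$ or reaches an end position of $I$. One of these must happen, since the sink has position 0.

* If it enters layer $p-1$, it pays length cost at least $m_i\rho^{p-1}\cdot\rho^{-(p-1)}=m_i$.
* Otherwise, every earlier vertex on the route has layer at least $p$ and depth at least $i$. The label entries $(p,1),\dots,(p,i)$ exist at all these vertices and are preserved by the edges between them. So the route uses at least $m_i$ distinct $(p,i)$-correct edges lying within $I$.

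Different intervals of one stage contain different horizontal edges. Let $X$ be the algorithm's total length cost and $F$ its set of bought horizontal edges. For $e\in F$, let $N_e$ count the stages, from the stage of its purchase onward, for which $e$ is correct. Summing over all requests gives

$$X+\sum_{e\in F}N_e\ \ge\ \frac{aB}2\cdot\frac M2.\tag{4}$$

The event that $e$ is bought in stage $(p_0,i_0)$ is determined by the bits $\xi(q,J)$ with $(q,\mathrm{level}(J))\le(p_0,i_0)$ lexicographically. Condition on these bits.

For $i\ge i_0$, the edge $e$ is $(p_0,i)$-correct with probability at most $2^{-(i-i_0)}$. For $p>p_0$, it is $(p,i)$-correct with probability at most $2^{-i}$. All stages have $i>a/2$, so by (3) the conditional expectation of $N_e$ is at most
$$2+B2^{-a/2}\le3.$$

Taking expectations in (4) gives $\mathbb E[X+|F|]\ge aBM/12$. By averaging, every randomized algorithm has expected cost at least $aBM/12$ on some fixed sequence. That sequence has $\mathrm{OPT}\le2M$, so the ratio is at least $aB/24$.

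For unit demands, replace each request of demand $d$ by $d$ consecutive unit requests. Either all copies fall in the first case and together pay at least $m_i$, or some copy falls in the second case. So (4) still holds. When $W=k$, there are at most $k$ unit requests. Their sources can be made distinct by attaching $k$ leaves of zero cost and length to every vertex. $\blacksquare$

## 6. Proof of Theorem 4

We return to the framework of Section 3, in an edge-weighted graph. To avoid a dependence on $W$, we share hubs and purchased paths among all length scales.

Take $K=2^a\ge\max(n,k)$ and set
$$\rho=2,\qquad R=3a,\qquad\sigma=4+2(4a+1)(a+6).$$

### Readiness and payments

For every vertex $v$ and cost scale $\mu$, keep a variable $x_{v,\mu}$, initially zero. For a task $(u,h,\mu)$, let
$$A=\{v:\delta_{h,\mu}(u,v)\le2\}.$$
The task is ready if $\sum_{v\in A}x_{v,\mu}\ge1$. A payment $y$ increases $x_{v,\mu}$ by $(x_{v,\mu}+1/n)\,y/(R\mu)$ for each $v\in A$.

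Let $Y_{v,\mu}$ be the total of the payments that update $x_{v,\mu}$. The proofs of Lemma 8(b) and (c), with $\mu$ in place of $c_v$, give
$$\sum_{v,\mu}\mu\,x_{v,\mu}\le\frac{2Y}R,\qquad Y_{v,\mu}\le2R\mu\ln(4n).$$
Since $u\in A$, an attempt makes $O(R\log n)$ payments to each task.

Let $\kappa_v$ be the total cost of the optimum's edges incident to $v$. Thus $\sum_v\kappa_v\le2\,\mathrm{OPT}$. For a good task, follow its optimal path from $u$ up to and including the edge at which the cumulative cost first exceeds $\mu$. Each of these edges has its first endpoint in $A$. Hence $\sum_{v\in A}\kappa_v\ge\mu$.

The good payments at cost scale $\mu$ therefore total at most
$$\sum_v\frac{\kappa_v}\mu Y_{v,\mu}\le4R\ln(4n)\,\mathrm{OPT}.$$
Lemma 6(b) and (c) give $Y=O(a^3)\,\mathrm{OPT}$.

### Hubs

Give each pair $(v,\mu)$ a set of $R$ independent uniform thresholds in $(0,1)$. The pair becomes a hub of weight $\mu$ when $x_{v,\mu}$ reaches one of them.

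Assign each task of a successful attempt a hub $(v,\mu)$ with $v\in A$. If none exists, make $(u,\mu)$ a hub and use it. The payments are deterministic and the task is ready, so this exception has probability at most $e^{-R}\le K^{-3}$. By Lemma 6(d), the hubs have expected total weight at most $2Y+\mathrm{OPT}$.

### Canonical paths

Fix vertices $z,w$, a power of two $\eta$, and an integer $t\ge1$. Let $h^*(z,\eta,t,w)$ be the infimum of the powers of two $h$ with $\delta_{h,\eta}(z,w)\le t$, or $\infty$ if there are none.

When $h^*$ is finite, fix a $z$–$w$ path $Q(z,\eta,t,w)$ of cost at most $t\eta$ and length at most $th^*$. For $h^*=0$ such a path exists because there are finitely many paths.

Given one feasible $h$, this path can be found in polynomial time. First search for a zero-length path of cost at most $t\eta$. If there is none, then $th^*$ is at least the smallest positive edge length, and repeatedly halving $h$ finds $h^*$.

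### Routing

Independently of the hubs, give each vertex $w$ a shift
$$g_w=\min\{a,\lfloor\log(1/U_w)\rfloor\},$$
where the $U_w$ are independent and uniform in $(0,1)$.

For a successful attempt, form the chain (1). Consider a link whose hubs lie at $v$ and $v'$. Let $\eta$ be twice its price, and write $\delta=\delta_{h,\eta}$. The definitions of $A$ and $\nu$ give $\delta(v,v')\le6$.

Choose $w$ minimizing $\delta(v,w)-g_w$. Comparing with the choice $w=v$ shows that $\delta(v,w)\le a$. For each $z\in\{v,v'\}$, put
$$t=\max\{1,\lceil\delta(z,w)\rceil\}\le a+6$$
and buy $Q(z,\eta,t,w)$. These two paths join $v$ to $v'$ with length at most $2(a+6)h$.

Also buy paths from $s_i$ and $t_i$ to their end hubs, each of cost at most $2\mu_i^0$ and length at most $2h$. The whole route has length at most $\sigma h$.

### Cost of the canonical paths

By the choice of $w$ and the triangle inequality, each $z\in\{v,v'\}$ satisfies
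$$\delta(z,w)-g_w\le\delta(z,w')-g_{w'}+12\quad\text{for all }w'.$$
Since $\delta(z,w)\ge t-1$, it follows that

$$g_w\ge g_{w'}-13\quad\text{whenever }\delta(z,w')\le t.\tag{5}$$

Fix $(z,\eta,t)$ and order the vertices by $h^*(z,\eta,t,\cdot)$, breaking ties in a fixed way. For every length scale $h$, the ball $\{w':\delta_{h,\eta}(z,w')\le t\}$ is a prefix of this order.

Let $w$ be the $j$-th vertex, with $j\ge2$. Let $\Gamma$ be the largest shift among its predecessors. By (5), the path $Q(z,\eta,t,w)$ can be bought, at any length scale, only if $g_w\ge\Gamma-13$. The minimum of $j-1$ independent uniform variables has mean $1/j$, so this event has probability at most
$$2^{13}\,\mathbb E[2^{-\Gamma}]\le2^{13}\left(2^{-a}+\frac2j\right)=O(1/j).$$
Thus, for each $(z,\eta,t)$, the expected number of canonical paths that can ever be bought is $O(\log n)$.

A hub $(z,\mu)$ uses only $\eta\in\{\mu,2\mu\}$ and $t\le a+6$. Each of its paths costs $O(a\mu)$. Since the shifts are independent of the hubs, its expected cost given the hubs is $O(a^3\mu)$.

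Together with Lemma 6(a), this bounds the expected total cost by
$$O(a^3)(Y+\mathrm{OPT})=O(a^6)\,\mathrm{OPT}.$$
If $k$ is unknown, double $a$ and restart whenever the number of requests exceeds $2^a$. The bounds for the epochs form a geometric series, and the final $a$ is $O(\log(nk))$. $\blacksquare$
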